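\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}

\title{Homological Closing Results for\\ Three--Dimensional Reeb Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The asymptotic cycle of an invariant measure is the homology class around which its orbits wind on average. For hyperbolic flows these classes are approximated by periodic orbits. For general Reeb flows, the special case of the Liouville measure is already the problem for which $\mathcal H$--holomorphic maps were designed.

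We prove that on a closed contact three--manifold the asymptotic cycle of {\em every} invariant measure, taken in the complement of any link of periodic orbits, is a limit of positive combinations of periodic orbits. The class of the Liouville measure lies in the relative interior of the resulting cone. No genericity is assumed. The same holds for rational area--preserving surface diffeomorphisms in every mapping class. It follows that periodic orbits decide which cohomology classes are dual to Birkhoff sections.
\end{abstract}

\section{Introduction}

A holomorphic curve in a symplectization produces periodic Reeb orbits together with a homological relation among them. Abbas, Cieliebak and Hofer \cite{ACH} conjectured that every Reeb flow on a closed manifold has a null--homologous link of periodic orbits, and proved this for planar contact structures. To reach the remaining three--manifolds they proposed $\mathcal H$--holomorphic maps, whose existence and compactness were studied in \cite{Abbas,vB,DF}.

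The conjecture says that periodic orbits can imitate, in homology, one particular invariant measure, namely the Liouville measure. We ask the same question for all invariant measures, and we keep track of linking numbers as well. Can a Reeb flow drift in a homological direction that its periodic orbits do not see?

Let $\lambda$ be a smooth contact form on a closed connected three--manifold $Y$, with Reeb vector field $R$. Let $L$ be a finite, possibly empty, union of periodic orbits. Replacing each component of $L$ by its torus of normal directions gives a compact manifold $Y_L$ with interior $Y\setminus L$. The flow extends smoothly to $Y_L$.

\begin{definition}[\cite{Sch}]
The {\em asymptotic cycle} of a finite invariant measure $\mu$ on $Y_L$ is the class $[\mu]\in H_1(Y_L;\R)$ given by
\[
\langle[\eta],[\mu]\rangle=\int\eta(R)\,d\mu\qquad\text{for all closed 1--forms }\eta .
\]
We write $\cR_L$ for the cone of all asymptotic cycles.
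\end{definition}

The measure $dt$ on a periodic orbit has the homology class of that orbit. The invariant measures on a boundary torus $T$ all have the same class up to scale. We denote it by $v_T$. It records a component of $L$ together with its transverse rotation number.

\begin{definition}
The {\em periodic cone} $\cP_L\subset\cR_L$ is the convex cone generated by the periodic orbits in $Y\setminus L$ and the classes $v_T$.
\end{definition}

We show that the two cones have the same closure (Theorem \ref{thm:reeb}). The proof passes to the return map of a Birkhoff section. Periodic Floer homology, applied with a varying invariant measure, closes up all {\em rational} asymptotic cycles (Section \ref{sec:rational}). The main difficulty is to exclude irrational directions. We show that the mapping class of the return map is supported in invariant open sets whose homology is already spanned by periodic orbits (Section \ref{sec:trivial}). Inside these sets the map can be changed without creating periodic orbits in new directions. This allows us to undo the mapping class and to apply a theorem about maps isotopic to the identity (Section \ref{sec:proofs}).

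\section{Main Results}

We first recall what is known. For Anosov flows, periodic orbits generate the cone of asymptotic cycles by the closing lemma, and Fried \cite{Fried} used them to characterize cross sections. For $C^\infty$--generic Reeb flows in dimension three, periodic orbits approximate the Liouville measure \cite{Irie}. For arbitrary ones, Taubes \cite{Taubes} found periodic orbits in a homology class determined by $c_1(\ker\lambda)$; see \cite{SZ} for further cases of the conjecture of \cite{ACH}. Recently Lin and Liu \cite{LL} proved that there are always two or infinitely many periodic orbits, and Cristofaro-Gardiner and Edtmair \cite{CGE} proved that there is always a Birkhoff section. We use the latter result.

More is known for area--preserving surface maps isotopic to the identity. The closest result to ours is due to Guih\'eneuf, Le Calvez and Passeggi \cite{GLP}, who approximate ergodic rotation vectors by periodic ones (Theorem \ref{thm:glp} below). Boyland's conjecture asks that the rotation vector of the area be interior to the rotation set. It was proved for the torus in \cite{AZ,LT1}, for the annulus in \cite{LT1,CT}, and for large rotation sets in higher genus in \cite{Gui}. The return map of a Birkhoff section is in general not isotopic to the identity.

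\begin{theorem}\label{thm:reeb}
For every contact form on a closed connected three--manifold and every finite union $L$ of periodic orbits:
\begin{enumerate}[(i)]
\item $\cR_L$ is contained in the closure of $\cP_L$;
\item the class of the Liouville measure $\lambda\wedge d\lambda$ lies in the relative interior of $\cP_L$.
\end{enumerate}
\end{theorem}

For $L=\emptyset$ no closure is needed.

\begin{corollary}\label{cor:closed}
The asymptotic cycles in $H_1(Y;\R)$ form a linear subspace defined over $\Q$. Each of them is a non--negative combination of at most $b_1(Y)$ periodic orbits. Every periodic orbit belongs to a link of periodic orbits that, with positive multiplicities, vanishes in $H_1(Y;\Z)$.
\end{corollary}

The last sentence contains the conjecture of \cite{ACH} in dimension three. Part (i) of the theorem extends Fried's criterion to all Reeb flows. Note that a global cross section in $Y_L$ is a Birkhoff section with boundary in $L$.

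\begin{corollary}\label{cor:fried}
A class $y\in H^1(Y_L;\Z)$ is dual to a global cross section of the flow on $Y_L$ if and only if $y(v_T)>0$ for every boundary torus and
\[
\inf_\gamma\ y(\gamma)/\mathrm{period}(\gamma)>0,
\]
where $\gamma$ ranges over the periodic orbits in $Y\setminus L$.
\end{corollary}

Now let $f$ be an orientation--preserving homeomorphism of a compact connected surface $S$, with mapping torus $M$. Invariant measures of $f$ suspend to invariant measures of the flow on $M$. So we have cones $\cP\subset\cR\subset H_1(M;\R)$, defined as above. The {\em rotation set} of $f$ consists of the classes of invariant probability measures. It is compact, and $\cR$ is the closed cone over it.

\begin{theorem}\label{thm:surface}
Let $f$ be a smooth diffeomorphism of a closed connected surface, in any mapping class, preserving an area form $m$ of total area one. Suppose that $[m]\in H_1(M;\R)$ is rational. Then the rotation set is the closed convex hull of the rotation vectors of periodic orbits, and $[m]$ lies in its relative interior.
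\end{theorem}

Both theorems follow from a statement about surfaces with boundary.

\begin{definition}
Let $S$ be a compact connected oriented surface with non--empty boundary, and let $\omega$ be a smooth 2--form that is positive on the interior. A smooth diffeomorphism $f$ of $S$ is {\em exact} if $f^*\beta-\beta$ is exact for some primitive $\beta$ of $\omega$. We write $m$ for the measure given by $\omega$.
\end{definition}

An $\omega$--preserving map is exact if and only if the suspension of $\omega$ is exact on $M$. By duality this means that $[m]$ lies in the image of $H_1(\partial M;\R)$.

\begin{theorem}\label{thm:exact}
For an exact diffeomorphism, (i) $\cR=\overline\cP$, and (ii) $[m]$ lies in the relative interior of $\cP$.
\end{theorem}

These results concern homology classes. They give no bound on the periods of the approximating orbits.

\section{Rational Classes and Periodic Orbits}\label{sec:rational}

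Unless stated otherwise, $f$ is exact from now on. Let $\sigma\in H^1(M;\Z)$ be the class of the projection to the circle. For $y\in H^1(M;\R)$ we write $y(\mu)=\langle y,[\mu]\rangle$. Put
\[
V=\mathrm{span}\,\cP,\qquad E=V+\mathrm{image}\,H_1(\partial M;\R).
\]
The subspace $E$ is defined over $\Q$ and contains $[m]$.

We will often replace $f$ by an iterate, or blow up a periodic orbit to a union of boundary circles. The new map is again exact. The natural map between the mapping tori sends $\cR$ onto $\cR$, sends $\cP$ onto $\cP$, and sends $[m]$ to a positive multiple of $[m]$.

We use the non--vanishing of periodic Floer homology in the following form. See \cite[Theorem 1.4]{CGPZ}, and \cite{CGPPZ} and \cite[Section 4.1]{Pr} for the bound on the degree.

\begin{theorem}\label{thm:pfh}
Let $h$ be an area--preserving diffeomorphism of a closed surface of genus $g$, and let $c_1$ be the Chern class of the vertical bundle of its mapping torus. Let $\Gamma$ be an integral class with $\sigma(\Gamma)>\max(2g-2,0)$ such that $2PD(\Gamma)+c_1$ is a real multiple of the class of the suspended area form. Then $\Gamma$ is a sum of classes of periodic orbits.
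\end{theorem}

The passage to homeomorphisms in the next lemma follows \cite{Pr}.

\begin{lemma}\label{lem:closed}
Let $h$ be an orientation--preserving homeomorphism of a closed connected surface. Suppose that it preserves a finite non--atomic measure $\nu$ of full support, and that $[\nu]$ is rational. Then $[\nu]\in\overline\cP$.
\end{lemma}

\begin{proof}
By \cite{OU} we may assume that $\nu$ is a smooth area form. Then $h$ is a uniform limit of area--preserving diffeomorphisms $h_n$ \cite{Oh}. For large $n$ the mapping tori are canonically identified, and the classes of the area converge to $[\nu]$. They all have the same value under $\sigma$. After composing $h_n$ with a symplectic isotopy of small flux, they are therefore equal to $[\nu]$.

Let $a$ be an integral positive multiple of $[\nu]$. Oriented three--manifolds are parallelizable, so there is an integral class $e$ with $2PD(e)=-c_1$. For large $k$, Theorem \ref{thm:pfh} gives periodic orbits of $h_n$ with total class $ka+e$. Their periods are bounded independently of $n$. A subsequence converges to periodic orbits of $h$ with the same total class. Now divide by $k$ and let $k\to\infty$.
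\end{proof}

\begin{proposition}\label{prop:rational}
If $\mu$ is a finite invariant measure with $[\mu]\in H_1(M;\Q)+E$, then $[\mu]\in\overline\cP$.
\end{proposition}

\begin{proof}
The atomic part of $\mu$ and its part on $\partial S$ have classes in $\overline\cP\subset E$, so we may discard them. Blow up finitely many periodic orbits whose classes span $E$ modulo the boundary. The kernel of the induced map on $H_1$ is spanned by meridians. So we may assume that $[\mu]$ is rational modulo the image of $H_1(\partial M;\R)$.

Fix $\delta>0$ and a boundary torus $T$. Let $b$ be the return map of $f$ to one of the boundary circles in $T$, with rotation number $\theta$. Use the coordinate $q=\frac1N\sum_{k<N}b^k$ with $N$ large. Then $b$ is the rotation by $\theta$ composed with the time--one map of a time--dependent vector field $X_t$ with $|X_t|<\delta$.

On $S^1\times[0,1]$ consider the Hamiltonian $\chi(p)X_t(q)$. Here $\chi$ vanishes at $0$, at $1$ and on a middle interval, $\chi'=1$ near $0$ and $1$, and $|\chi'|\le1$. Compose its time--one map with the rotation by $\theta$, and with a shear of size less than $\delta$ supported over the middle interval. The result preserves $dq\,dp$, equals $b$ on both boundary circles, and moves $q$ by an amount within $2\delta$ of $\theta$.

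Join two copies of $M$ by the mapping tori of these annulus maps. We obtain the mapping torus of a homeomorphism $h$ of a closed surface, with a folding map to $M$. Put the measure $\mu+\delta m$ on both copies, and a multiple of $dq\,dp$ of mass less than $\delta$ on each annulus. As the multiple and the shear vary, the class of the latter measure sweeps out an open subset of $H_1(T;\R)$. So we can make the total class rational, and Lemma \ref{lem:closed} applies.

The total class folds to $2[\mu]+O(\delta)$. A periodic orbit of $h$ folds either to a periodic orbit of $f$, or to a class whose direction is $O(\delta)$--close to that of some $v_T$. Let $\delta\to0$.
\end{proof}

\section{Horseshoes and Trivial Sets}\label{sec:trivial}

Let $\Pi$ be the universal cover of $S$, and let $G\cong\pi_1(M)$ be the group of all lifts of all powers of $f$. Let $g$ be a lift of $f^n$. Close up an orbit segment of length $n$ by the projection of a path from $g\tilde x$ to $\tilde x$. The resulting class $[g]\in H_1(M;\Z)$ does not depend on $\tilde x$. It is additive in $g$, and $\sigma(g)=n$.

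Let $U\subset\mathrm{int}\,S$ be an open disc with lift $\tilde U$. A {\em return} of $U$ is an element $g\in G$ with $\sigma(g)>0$ and $g\tilde U\cap\tilde U\ne\emptyset$.

\begin{definition}
An invariant open set $W\subset\mathrm{int}\,S$ is {\em trivial} if every loop in its suspension has class in $V$. It {\em carries} a simple closed curve $c$ if $c$ is isotopic to a curve in $W$.
\end{definition}

\subsection{Closing Near a Horseshoe}

The use of a rectangle bounded by invariant manifolds in the next proof goes back to Addas-Zanata \cite{AZ}.

\begin{proposition}\label{prop:closing}
Let $\nu$ be an ergodic probability measure of positive entropy. Then there are an open disc $U$ with $\nu(U)>0$ and a bounded set $K\subset\cP$ such that every return $g$ of $U$ satisfies $[g]+\kappa\in\overline\cP$ for some $\kappa\in K$.
\end{proposition}

\begin{proof}
By Pesin theory and Katok's closing lemma (\cite{Katok}, \cite[Section 2]{BCS}) there are a hyperbolic periodic orbit $O$ and an embedded square $Q=[-3,3]^2\subset\mathrm{int}\,S\setminus O$ with the following properties. The vertical segments at $\pm2,\pm3$ lie in $W^s(O)$, the horizontal segments at $\pm2,\pm3$ lie in $W^u(O)$, and $\nu((-1,1)^2)>0$. Indeed, the local invariant manifolds of a Pesin block have measure zero. So a typical point has others on both sides, and these are $C^1$--limits of arcs in the invariant manifolds of a single periodic orbit.

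Choose $n_0$ so that, for $n\ge n_0$, the map $f^n$ sends the vertical sides off $Q$ and $f^{-n}$ sends the horizontal sides off $Q$. Let $U\subset(-1,1)^2$ be a disc of positive measure, so small that its returns have $\sigma\ge n_0$. Identify $Q$ with a lift. The lines at $\pm1$ cut it into vertical strips $Q^v_-,Q^v_0,Q^v_+$ and horizontal strips $Q^h_-,Q^h_0,Q^h_+$. Call a path in $Q$ {\em horizontal} if it joins the vertical sides.

By the inclination lemma, for $i,j\in\{\pm\}$ there is $k_{ij}\in G$ that maps a thin subrectangle of $Q^v_j$ of full height onto a subrectangle of $Q^h_i$ of full width. It has a fixed point, so $[k_{ij}]\in\cP$. Every path that crosses $Q^v_j$ from one side to the other has a subpath that $k_{ij}$ maps to a horizontal path in $Q^h_i$. Let $K$ be the convex hull of the four classes $[k_{ij}]$.

Let $g$ be a return. We claim that for one of the signs $i$, the image under $g$ of every horizontal path in $Q^h_i$ meets $Q^v_0$. Otherwise there are horizontal arcs in $Q^h_+$ and in $Q^h_-$ whose images miss $Q^v_0$. Together with parts of the vertical sides they bound a disc $D$ with $\tilde U\subset D\subset Q$. Then $gD$ meets $Q^v_0$ and $g(\partial D)$ does not, so $Q^v_0\subset gQ$. This is impossible, because $gQ$ misses the horizontal sides.

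The image of a horizontal path in $Q^h_i$ starts outside $Q$, avoids the horizontal sides and reaches $Q^v_0$. So it crosses $Q^v_j$ for some $j\in\{\pm\}$. Then $k_{ij}g$ maps a subpath to a horizontal path in $Q^h_i$ again. Iterating, we find points $x_l\in Q$, $l\ge0$, with $x_{l+1}=k_{ij_l}g\,x_l$.

Averaging along this orbit gives a finite invariant measure of class $[g]+\kappa$ with $\kappa\in K$. This class lies in $H_1(M;\Q)+E$, so Proposition \ref{prop:rational} applies.
\end{proof}

\begin{lemma}\label{lem:subsurface}
Let $U$ be as in Proposition \ref{prop:closing}, and let $H\subset G$ be generated by its returns. Then $W=\bigcup_{n\in\Z}f^n(U)$ is trivial. Moreover $H_0=H\cap\pi_1(S)$ is the fundamental group of a compact connected incompressible subsurface $N$, and $W$ carries every simple closed curve in $N$.
\end{lemma}

\begin{proof}
The group $H$ is the stabilizer of the component of $G\cdot\tilde U$ containing $\tilde U$. So it is the image of the fundamental group of the suspension of $W$. Every return has $[g]\in\overline\cP-K\subset V$, and so $W$ is trivial.

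Likewise $H_0$ is the image of $\pi_1(W_0)$, where $W_0$ is the component of $W$ containing $U$. Exhaust $W_0$ by compact connected subsurfaces and fill in their complementary discs. The isotopy type stabilizes, and this gives $N$. Curves in $N$ can be isotoped off the filled discs.
\end{proof}

\subsection{Pseudo--Anosov Pieces}

Suppose that $\chi(S)<0$. Give $S$ a hyperbolic metric with geodesic boundary, and compactify $\Pi$ to a closed disc $\overline\Pi$, on which $G$ acts. We use standard Nielsen--Thurston theory \cite{HT}.

After passing to an iterate, $f$ is isotopic to a map $\psi$ that preserves every boundary circle, reducing curve and piece, and is the identity or pseudo--Anosov on each piece. Every $g\in G$ is at bounded distance from a lift $g^\psi$ of a power of $\psi$, and the two agree on the limit set.

For a piece $\Sigma$ fix a lift $\tilde\Sigma$, and let $G_\Sigma$ consist of those $g$ for which $g^\psi$ preserves $\tilde\Sigma$. Suppose that $\Sigma$ is pseudo--Anosov, $g\in G_\Sigma$ and $\sigma(g)\ne0$. Then $g^\psi$ has at most one fixed point in the interior of $\tilde\Sigma$. If it has one, it preserves no boundary line of $\tilde\Sigma$.

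The horseshoe in the following proof is a local form of Handel's global shadowing \cite{Han}.

\begin{proposition}\label{prop:pa}
Let $\Sigma$ be a pseudo--Anosov piece.
\begin{enumerate}[(a)]
\item If $y\in H^1(M;\R)$ does not vanish on $G_\Sigma$, then $f$ has an ergodic measure $\nu$ of positive entropy with $y(\nu)\ne0$.
\item Some iterate of $f$ has a trivial set that carries every simple closed curve in $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a regular interior periodic point of $\psi$ in $\Sigma$, with lift $\tilde x\in\tilde\Sigma$. Choose $g$ with $\sigma(g)>0$ so that $g^\psi$ fixes $\tilde x$ and its four half--leaves.

Call $h\in\pi_1(\Sigma)\setminus\{1\}$ {\em crossing} if the unstable leaf of $h\tilde x$ meets the stable leaf of $\tilde x$. Crossing elements generate $\pi_1(\Sigma)$. Indeed, translates of both leaves are dense in $\tilde\Sigma$, and in a foliation box all stable plaques meet all unstable ones. So the graph that joins two translates of $\tilde x$ when their leaves meet is connected. Fix a crossing element $h$. In case (a), choose it so that $y(g)$ and $y(h)$ are not both zero.

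Let $e_1,e_2\in\partial\overline\Pi$ be the ends of the unstable leaf of $\tilde x$, and $r_1,r_2$ those of the stable leaf. Each $e_i$ is an attracting fixed point of $g$ on $\overline\Pi$, and its basin contains the open arc from $r_1$ to $r_2$ through $e_i$. To see this, consider the half--discs around $e_i$ cut off by regular stable leaves. The map $g^\psi$ multiplies their transverse distance from $\tilde x$ by a constant greater than one, and $g$ is at bounded distance from $g^\psi$. The same holds for $g^{-1}$ and the points $r_i$.

Divide the boundary circle into four closed arcs around $e_1,r_1,e_2,r_2$. Choose compact neighborhoods $\cA_1,\cB_1,\cA_2,\cB_2$ of these arcs inside the respective basins. The complement $\cK$ of their interiors is a compact subset of $\mathrm{int}\,\Pi$. Put
\[
g_1=g^{2n},\qquad g_2=g^nhg^n .
\]
Since $h$ is crossing, $he_1,he_2$ lie in different basins, and so do $h^{-1}r_1,h^{-1}r_2$. So for large $n$, each $g_\epsilon$ maps $\cA_1,\cA_2$ into the interiors of $\cA_1,\cA_2$ in some order. Each $g_\epsilon^{-1}$ does the same for $\cB_1,\cB_2$.

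For large $n$ we also have the following two properties.
\begin{itemize}
\item The maps $g_1^\psi,g_2^\psi$ form a Smale horseshoe on a small rectangle around $\tilde x$. Hence distinct positive words in $g_1,g_2$ of equal length are distinct elements of $G$, and no such word preserves a boundary line of $\tilde\Sigma$.
\item The deck transformations $g_2g_1^{-1}=g^nhg^{-n}$ and $g_2^{-1}g_1=g^{-n}h^{-1}g^n$ move $\cK$ off itself. This holds because no non--zero power of $g$ commutes with $h$, so these elements are pairwise distinct as $n$ varies.
\end{itemize}

Given $\epsilon\in\{1,2\}^\Z$, consider sequences with $x_{t+1}=g_{\epsilon_t}x_t$. The points $x_0$ whose forward sequence enters the interior of $\cA_1\cup\cA_2$ form two disjoint open sets, which contain two opposite boundary arcs. The same holds backwards for $\cB_1\cup\cB_2$ and the other two arcs. Four such open sets cannot cover a square. So some sequence stays in $\cK$ for all $t\in\Z$.

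By the second property, $x_0$ determines $\epsilon$. We obtain a compact set $\Lambda\subset\cK$ with a homeomorphism $\Theta$ that factors onto the full shift and is a finite--to--one lift of an iterate of $f$. Replace $f$ by this iterate.

Lift a Bernoulli measure with positive weights $p_1,p_2$ to an ergodic measure $\tilde\nu$ on $\Lambda$. Its projection $\nu$ has positive entropy and class $p_1[g_1]+p_2[g_2]$. A suitable choice of weights proves (a).

For (b), apply Proposition \ref{prop:closing} and Lemma \ref{lem:subsurface} to $\nu$, with a lift $\tilde U$ of positive $\tilde\nu$--measure. The numbers $\tilde\nu(\tilde U\cap\Theta^{-t}\tilde U)$ do not tend to zero. So $H$ contains two distinct words of equal length, and $H_0\ne1$.

Since $H$ normalizes $H_0$, the subsurface $N$ is periodic up to isotopy. So, up to isotopy, it contains $\Sigma$ or is disjoint from it. In the second case the limit set of $H_0$ lies in the closed arc cut off by a unique boundary line of $\tilde\Sigma$. Every word in $H$ would preserve that line, which is impossible. Hence $N$ contains $\Sigma$.
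\end{proof}

\subsection{Twist Annuli}

Let $c$ be a reducing curve or a boundary circle such that $\psi$ is the identity on the adjacent pieces. Let $\tau$ be a corresponding deck transformation, and let $\tilde F$ be a lift of $f$ that commutes with $\tau$. Remove the two fixed points of $\tau$ from $\overline\Pi$ and divide by $\tau$. This gives a closed annulus $\overline A$, whose interior $A$ covers $\mathrm{int}\,S$, and a homeomorphism $F$ of $\overline A$. If $S$ is an annulus we take $\overline A=S$.

Let $\rho_\pm$ be the rotation numbers of $\tilde F$ on the boundary circles $\partial_\pm$. We call $c$ a {\em twist curve} if $\rho_-\ne\rho_+$, and then we arrange that $\rho_-<\rho_+$.

A circle $\partial_\pm$ that comes from a boundary circle of $S$ has a neighborhood of finite measure. Otherwise we call it {\em ideal}. An ideal circle contains fixed points, namely the limit points of the adjacent piece. By the Hopf decomposition, almost every point of $A$ is either recurrent in both time directions, or converges to an ideal circle in each direction.

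Exactness implies that $F$ has zero flux:
\begin{equation}\label{eq:flux}
m(B\setminus F(B))=m(F(B)\setminus B)
\end{equation}
whenever $B$ contains a neighborhood of one boundary circle and misses a neighborhood of the other. In particular, every essential simple closed curve meets its image. By the Poincar\'e--Birkhoff theorem \cite{Guillou}, every rational number in $(\rho_-,\rho_+)$ is the rotation number of a periodic point. It follows that $[\tau]$ and $[\tilde F]$ lie in $V$.

Write $w\rightsquigarrow w'$ if the forward orbit of every neighborhood of $w$ meets every neighborhood of $w'$. A {\em rotational horseshoe} (compare \cite{PT}) is a compact invariant set of an iterate that, after a finite extension, factors onto the shift $\{1,2\}^\Z$ in such a way that the lifted displacement after $t$ steps is
\begin{equation}\label{eq:walk}
d_{\epsilon_0}+\dots+d_{\epsilon_{t-1}}+O(1)
\end{equation}
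for two distinct integers $d_1,d_2$.

\begin{theorem}[Le Calvez--Tal]\label{thm:lt}
Let $F$ be a homeomorphism of the open annulus isotopic to the identity. If $w_0,w_1$ are fixed points with different rotation numbers and $w_0\rightsquigarrow w_1\rightsquigarrow w_0$, then $F$ has a rotational horseshoe.
\end{theorem}

This comes from \cite{LT2}. We need to know that the horseshoe is rotational, so we give the argument in the appendix.

We apply the theorem to $\overline A$ with collars attached, on which $F$ acts as a product. We may also first collapse an invariant arc in each boundary circle. Any two fixed points on one circle lie in such an arc. We call $F$ {\em chaotic} if a rotational horseshoe arises in this way.

In that case, after passing to an iterate, the Bernoulli measures lift to ergodic measures of positive entropy. These give no mass to the boundary or to the collars, so they live on $A$. They project to ergodic measures of positive entropy on $S$, because the projection is countable--to--one.

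The next proof uses ideas from \cite{FLC}.

\begin{proposition}\label{prop:annulus}
Let $c$ be a twist curve. Pass to an iterate and a lift with $\rho_-<-1$ and $\rho_+>1$. If $F$ is not chaotic, there is an essential connected invariant open set $W\subset A$ whose closure misses the ideal circles, with the following property. Every point of $W$ lies in an open disc $D$ such that
\begin{equation}\label{eq:rot}
\tilde F^n\tilde D\cap\tau^l\tilde D\ne\emptyset,\quad n>0\qquad\Longrightarrow\qquad|l|<n .
\end{equation}
\end{proposition}

\begin{proof}
For $k=0,\pm1$ let $X_k\subset A$ be the compact non--empty set of fixed points with rotation number $k$.

{\em Step 1. If both circles are ideal, they have disjoint invariant neighborhoods.} Suppose that orbits run from arbitrarily small neighborhoods of $\partial_+$ to arbitrarily small neighborhoods of $\partial_-$, and also the other way. The relation $\rightsquigarrow$ between the two circles is closed, and it is invariant in each variable. So it holds between fixed points, in both directions. Collapsing arcs and applying Theorem \ref{thm:lt} shows that $F$ is chaotic.

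Hence, say, the forward orbit $B$ of some open neighborhood of $\partial_+$ misses a neighborhood of $\partial_-$. Since $F(B)\subset B$, equation (\ref{eq:flux}) gives $F(\overline B)=\overline B$. Then $\overline B$ and its complement are the required neighborhoods.

{\em Step 2. Every $w\in X_0$ has a neighborhood whose orbit stays away from the ideal circles.} Suppose that this fails for $\partial_+$. Then for any neighborhoods of $w$ and of $\partial_+$, a set of orbits of positive measure meets both. By Step 1, almost every such orbit is recurrent or tends to $\partial_+$ in both directions. In either case it runs from each neighborhood to the other. So $b'\rightsquigarrow w\rightsquigarrow b$ for some fixed points $b,b'\in\partial_+$. Collapsing an arc shows that $F$ is chaotic.

The orbit of a small neighborhood of $w$ therefore has finite measure, and almost all of its points are recurrent. If a point $w'\in X_{\pm1}$ lay in the closure of this orbit for all neighborhoods of $w$, recurrence would give $w\rightsquigarrow w'\rightsquigarrow w$. So we can cover $X_0$ by finitely many small discs $D_i$, centered in $X_0$, such that the closure of their orbit $W'$ misses $X_1$, $X_{-1}$ and the ideal circles. We take them so small that $\tilde D_i$ is disjoint from its translates and from its images under $\tau^{\pm1}\tilde F$.

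{\em Step 3. An index count.} Let $O\subset A$ be an invariant open set of finite measure whose frontier misses $X_k$. Suppose that $O$ is an essential annulus, or a disc that meets $X_k$. We claim that the fixed point index of $X_k\cap O$ is $\chi(O)$.

If $\tau^{-k}\tilde F$ fixed a prime end of the lift of $O$, then by preservation of area all small crosscuts defining it would meet their images. They would accumulate on a point of $X_k$ in the frontier, as in \cite{CL}. So no prime end is fixed, and the claim is the Lefschetz formula on the prime end compactification. For the same reason, $X_0$ has total index zero in $\overline A$.

The set $W'$ has finitely many components, and each is invariant. If none were essential, filling them in would cover $X_0$ by finitely many disjoint invariant discs, each of index one. So some component $W$ is essential. Let $O$ be the open annulus obtained by filling it in.

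The set $X_1\cap O$ misses $\overline W$. So it is covered by finitely many components of $O\setminus\overline W$. These are invariant discs, each of index one. The total index is $\chi(O)=0$, and hence $X_1\cap O=\emptyset$. Likewise $X_{-1}\cap O=\emptyset$.

{\em Step 4.} The map $g=\tau^{-1}\tilde F$ has no fixed point on the plane $\tilde O$. By Franks' lemma \cite{Franks} it has no periodic chain of free discs. For $D_i\subset W$, the disc $g\tilde D_i$ meets $\tau^{-1}\tilde D_i$. If $\tilde F^n\tilde D_i$ met $\tau^l\tilde D_i$ with $l\ge n$, translates of $\tilde D_i$ would form such a chain. So $l<n$, and in the same way $l>-n$. Finally, $W$ is covered by iterates of these discs.
\end{proof}

\begin{proposition}\label{prop:twist}
If $c$ is a twist curve in the interior of $S$, then some iterate of $f$ has a trivial set that carries $c$.
\end{proposition}

\begin{proof}
Suppose first that $F$ is chaotic. Pass to an iterate, and apply Proposition \ref{prop:closing} to the projection of a measure on the horseshoe. Some lift of $U$ to $A$ has positive measure. The measure of the set of its points that return at time $t$ does not tend to zero.

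If $H$ contained no non--zero power of $\tau$, the displacement of these points would be determined by $t$ up to a bounded error. But the probability that (\ref{eq:walk}) lies in a given interval of bounded length tends to zero. So $H_0$ contains a non--zero power of $\tau$, and $c$ is isotopic into $N$. Now apply Lemma \ref{lem:subsurface}.

Otherwise let $W$ be given by Proposition \ref{prop:annulus}. Both circles are ideal, so $W$ is relatively compact in $A$. We claim that it projects injectively to $S$. The pairs of distinct points of $W$ with the same projection form a surface of finite area, invariant under $F\times F$. If it is not empty, it has a recurrent point.

This gives $\tilde x$ in the lift of $W$, an element $h\in\pi_1(S)\setminus\langle\tau\rangle$, and elements $g=\tau^{-l}\tilde F^n$ and $g'=\tau^{-l'}\tilde F^n$ with $n>0$ that almost fix $\tilde x$ and $h\tilde x$ respectively. Then $g=h^{-1}g'h$. So $g$ commutes with $h^{-1}\tau h$ and fixes the endpoints of its axis. These endpoints project to $\partial_\pm$. Hence $l/n=\rho_\pm$, which contradicts (\ref{eq:rot}).

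The projection of $W$ carries $c$. The loops in its suspension lie in the group generated by $\tau$ and $\tilde F$, so it is trivial.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Undoing the Mapping Class}

We will reduce Theorem \ref{thm:exact}(i) to the following part of \cite[Theorem A]{GLP}.

\begin{theorem}[Guih\'eneuf--Le Calvez--Passeggi]\label{thm:glp}
Let $h$ be a homeomorphism of a closed oriented surface of genus at least two, isotopic to the identity. Suppose that $h$ preserves a probability measure of full support whose rotation vector is a real multiple of an integral class. Then the rotation vector of every ergodic measure is a limit of rotation vectors of periodic orbits.
\end{theorem}

Call $(f,z,\mu)$ a {\em bad triple} if $f$ is exact, $z\in H^1(M;\R)$ vanishes on $E$, and $\mu$ is an ergodic measure with $z(\mu)\ne0$. A bad triple gives one for every iterate of $f$, and for every lift to a finite cover of $S$.

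\begin{lemma}\label{lem:undo}
Let $(f,z,\mu)$ be a bad triple. Let $W\subset\mathrm{int}\,S$ be an invariant open set such that $z$ vanishes on the suspension of $W$, and let $c\subset W$ be a simple closed curve. Then either Dehn twist about $c$ has a representative $\Delta$, supported in $W$, such that $f'=f\circ\Delta$ belongs to a bad triple $(f',z',\mu)$. The class $z'$ vanishes on the new suspension of $W$.
\end{lemma}

\begin{proof}
Take a thin annulus around $c$, with coordinates in which $\beta=p\,dq$ up to an exact form. Let $\Delta(q,p)=(q+a(p),p)$, where $a$ passes from $0$ to $\pm1$. Then $\Delta^*\beta-\beta$ equals $p\,a'(p)\,dp$ up to an exact form. Adding a bump function to $a$ makes the integral of $p\,a'(p)$ vanish. So $\Delta$ and $f'$ are exact.

A class $z$ is represented by a closed 1--form $\zeta$ on $S$ and a function $u$ with $f^*\zeta-\zeta=du$. Then $z(\nu)=\int u\,d\nu$ for all invariant measures $\nu$. By hypothesis there is a function $k$ on $W$ with
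\[
\zeta=dk,\qquad u=k\circ f-k\qquad\text{on }W.
\]
In particular $\mu(W)=0$. Otherwise the Birkhoff sums of $u$ would be bounded along the returns to a compact subset of $W$, and $z(\mu)$ would vanish.

Changing the representative by a cut--off of $k$, we may assume that $k=0$ on the annulus. Then $f'^*\zeta-\zeta=d(u\circ\Delta)$, and the pair $(\zeta,u\circ\Delta)$ defines $z'$. On $W$ we have $u\circ\Delta=k\circ f'-k$. So $z'$ vanishes on the new suspension of $W$, and in particular on all periodic orbits in $W$. Outside $W$ neither the map nor the representative has changed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}(i)]
The cone $\cR$ is closed and contains $\cP$. By Proposition \ref{prop:rational} it suffices to show that $\cR\subset E$. If this fails, ergodic decomposition gives a bad triple. Then $\chi(S)<0$, since otherwise $H_1(M;\R)$ comes from the boundary.

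Suppose that there is a pseudo--Anosov piece $\Sigma$. By Proposition \ref{prop:pa}, after passing to an iterate, a single trivial set carries all simple closed curves in $\Sigma$. Dehn twists about these curves generate the pure mapping class group of $\Sigma$. Applying Lemma \ref{lem:undo} repeatedly, we obtain a bad triple whose mapping class is the identity on $\Sigma$ and is unchanged on the other pieces. After finitely many such steps no pseudo--Anosov piece is left.

The mapping class is now a product of non--zero powers of Dehn twists about disjoint, pairwise non--isotopic, non--peripheral curves. Each of these is a twist curve. We remove them one at a time with Proposition \ref{prop:twist} and Lemma \ref{lem:undo}, passing to iterates as needed.

We arrive at a bad triple with $f$ isotopic to the identity, so that $M=S\times S^1$. The genus of $S$ is positive, for otherwise $H_1(M;\R)$ comes from the boundary. Passing to a finite cover, we may assume that it is at least two.

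Collapse the boundary circles to points. This gives a homeomorphism of a closed surface $\widehat S$, isotopic to the identity by an isotopy that fixes these points. The class $z$ vanishes on the boundary tori, so it is pulled back from $H^1(\widehat S;\R)$. The class $[m]$ comes from the boundary, so $m$ has rotation vector zero.

By Theorem \ref{thm:glp} there are periodic orbits with rotation vectors arbitrarily close to that of $\mu$. Since $z(\mu)\ne0$, one of them has $z\ne0$. It is not a collapsed point, so it is a periodic orbit of $f$. This contradicts $z|_E=0$.
\end{proof}

\subsection{The Class of the Area}

\begin{proof}[Proof of Theorem \ref{thm:exact}(ii)]
By part (i), $\cP$ and $\cR$ have the same relative interior. Suppose that $[m]$ is not in it. Then some $y\in H^1(M;\R)$ is non--negative on $\cR$ and not identically zero there, while $y(m)=0$. By ergodic decomposition,
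\begin{equation}\label{eq:zero}
\text{the Birkhoff average of $y$ vanishes $m$--almost everywhere.}
\end{equation}

We claim that $y(\nu)=0$ for every ergodic $\nu$ of positive entropy. Suppose that $y(\nu)>0$, and take $U$ from Proposition \ref{prop:closing}. There is a constant $C>0$ with $y(g)\ge-C$ for all returns of $U$. A $\nu$--typical point $\tilde x\in\tilde U$ has a return $g_0$ with $g_0\tilde x\in\tilde U$ and $y(g_0)>C+1$.

Choose a disc $\tilde D\subset\tilde U$ around $\tilde x$, so small that $g_0\tilde D\subset\tilde U$ and all returns of $D$ have $\sigma>\sigma(g_0)$. If $g$ is a return of $D$, then $gg_0^{-1}$ is a return of $U$. Hence $y(g)\ge1$. Almost every point of $D$ returns with positive frequency, and this contradicts (\ref{eq:zero}). The claim follows.

Call $y/\sigma$ the {\em rate} of a class. The generators of $\cP$ do not all have the same rate, since $y(m)=0$ and $y$ does not vanish on $\cR$. After blowing up at most two orbits we have two boundary tori with different rates. The claim still holds for the new map.

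We now find a twist curve with $y(\tau)\ne0$. If $S$ is an annulus, its core will do. Otherwise pass to an iterate with normal form $\psi$. By the claim and Proposition \ref{prop:pa}(a), $y$ vanishes on $G_\Sigma$ for every pseudo--Anosov piece. Assign rates as follows.
\begin{itemize}
\item A pseudo--Anosov piece has rate zero.
\item An identity piece has the rate of the element $g$ with $\sigma(g)=1$ such that $g^\psi$ is the identity on a lift of the piece.
\item A boundary circle has the rate of its class $v_T$.
\end{itemize}
Everything adjacent to a pseudo--Anosov piece then has rate zero. Since $S$ is connected, the rate jumps across some curve $c$, and neither side of $c$ is pseudo--Anosov. The rates on its two sides are $r(\rho_\pm)$, where
\[
r(\rho)=y(\tilde F)-\rho\,y(\tau).
\]
So $c$ is a twist curve and $y(\tau)\ne0$.

All rational numbers in $(\rho_-,\rho_+)$ are rotation numbers of periodic orbits. So the non--constant affine function $r$ is non--negative on this interval, and hence positive there. If $F$ were chaotic, two Bernoulli measures with different weights would give measures of positive entropy with different rates. This contradicts the claim.

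So Proposition \ref{prop:annulus} applies. The set $W$ has finite measure, and almost all of its points are recurrent. By (\ref{eq:rot}) their returns have rate at least $\min_{[-1,1]}r>0$. This contradicts (\ref{eq:zero}).
\end{proof}

\subsection{Closed Surfaces and Reeb Flows}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
By Lemma \ref{lem:closed}, $[m]$ lies in the span of finitely many periodic orbits. Blow them up. Then $[m]$ comes from the boundary, so the new map is exact. Apply Theorem \ref{thm:exact}, blow down, and intersect the cones with the hyperplane $\sigma=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reeb}]
By \cite{CGE} the flow has a Birkhoff section. This is a compact immersed surface with boundary on a link $L_0$ of periodic orbits. Its interior is embedded in $Y\setminus L_0$ and transverse to the flow, and it meets every orbit segment of some fixed length.

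Intersection numbers with this surface grow at least linearly along orbits. So its dual class is positive on all non--zero invariant measures on $Y_{L_0}$. By Schwartzman's theorem \cite{Sch}, the flow on $Y_{L_0}$ has a connected global cross section, transverse up to the boundary. Blowing up $L$ as well gives a cross section $S$ in $M=Y_{L\cup L_0}$.

The return map is exact with $\beta=\lambda|_S$, and $m$ corresponds to the Liouville measure. The map $H_1(M;\R)\to H_1(Y_L;\R)$ sends $\cR$ onto $\cR_L$ and $\cP$ onto $\cP_L$. Linear maps send the relative interior of a convex set onto that of its image. So both parts follow from Theorem \ref{thm:exact}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
The Liouville class vanishes in $H_1(Y;\R)$, by Stokes' theorem. A convex cone with $0$ in its relative interior is a linear subspace. So $\cP_\emptyset$ is a subspace, spanned by integral classes, and it equals $\cR_\emptyset$. By Carath\'eodory's theorem each of its elements is a non--negative combination of linearly independent periodic orbits. For the class $-[\gamma]$, with $\gamma$ a periodic orbit, the coefficients are rational. Clearing denominators and torsion gives the last statement.
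\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fried}]
Necessity is clear. Conversely, pull $y$ back to $M=Y_{L\cup L_0}$. Return times to $S$ are bounded below, so $y\ge\varepsilon\sigma$ on $\cP$ for some $\varepsilon>0$. By Theorem \ref{thm:exact} this holds on $\cR$. So $y$ is positive on all non--zero invariant measures on $Y_L$, and Schwartzman's theorem applies.
\end{proof}

\section{Non--Closing Results}

The following examples show the limits of the theorems.

\begin{example}
An irrational linear flow on $T^3$ is the characteristic flow of a stable Hamiltonian structure, and it has no periodic orbit. So Theorem \ref{thm:reeb} fails for stable Hamiltonian structures. Its return map shows that rationality cannot be dropped from Theorem \ref{thm:surface}.
\end{example}

\begin{example}
Consider a star--shaped hypersurface $\{h(\pi|z_1|^2,\pi|z_2|^2)=1\}$ in $\mathbb C^2$, and let $L$ be the Hopf link. An invariant torus has asymptotic cycle proportional to $\nabla h$. Suppose that the slope of $\nabla h$ has an irrational maximum, attained only away from $L$. Then the corresponding class lies in $\cR_L$ but not in $\cP_L$, so the closure is needed. For an irrational ellipsoid there is no periodic orbit outside $L$, so the classes $v_T$ are needed.
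\end{example}

\begin{example}
For $\cos z\,dx+\sin z\,dy$ on $T^3$, the asymptotic cycles fill the $xy$--plane. No single periodic orbit is null--homologous, and none has an irrational direction. So one has to allow combinations of orbits, and the subspace in Corollary \ref{cor:closed} can be proper.
\end{example}

\appendix
\section{Rotational Horseshoes}

We prove Theorem \ref{thm:lt}, following Le Calvez and Tal and using the language of \cite{LT1,LT2}. Replace $F$ by $F^2$. Choose a maximal identity isotopy for which $w_0$ has negative and $w_1$ has positive rotation number, and a foliation transverse to it. Lifts are taken to the universal cover of the domain of the isotopy. We need three facts.

\begin{enumerate}[(F1)]
\item Every finite piece of the transverse trajectory of a point is a subpath of the trajectories of all nearby points \cite[Lemma 17]{LT1}.
\item If two admissible paths intersect transversally with respect to the foliation, then following the first up to the intersection, and the second afterwards, gives an admissible path \cite[Proposition 20]{LT1}.
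\item If a lift of an admissible path intersects its image under a deck transformation $\theta$ transversally, then an iterate of $F$ has a horseshoe whose symbols are distinct powers of $\theta$ \cite[Section 3]{LT2}. It is rotational if $\theta$ is essential in the annulus.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:lt}]
Suppose that there is no rotational horseshoe. Let $\Gamma$ be the transverse loop of $w_1$, with lift $\tilde\Gamma$ and deck transformation $\theta_1$. If $\tilde\Gamma$ met a translate $\theta\tilde\Gamma=\theta\theta_1\tilde\Gamma$ transversally, then one of $\theta$ and $\theta\theta_1$ would be essential, contrary to (F3). So $\Gamma$ is equivalent to a multiple of a simple loop \cite[Proposition 2]{LT1}.

The leaves that meet $\Gamma$ fill an essential annulus $\cU$, and every other leaf lies above or below it. Parametrize the leaves of a lift $\tilde\cU$ by $\R$, increasing along transverse paths, so that a generator $\theta$ of its stabilizer acts by $+1$. A transverse path enters or leaves $\tilde\cU$ through a boundary leaf on the upper or the lower side, at some parameter in $[-\infty,\infty]$.

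The transverse loop of $w_0$ winds negatively. So it meets a leaf $\phi$ outside $\cU$, say below. By (F1) there is an admissible path $\gamma$ that starts on $\phi$ and ends with five turns along $\Gamma$. There is also an admissible path $\gamma'$ that starts with five turns along $\Gamma$ and ends on $\phi$.

Let $s$ be the side through which $\gamma$ last enters $\cU$, and let $\alpha$ be the part of $\gamma$ from then on. There is an admissible passage $\delta$ through $\cU$ that leaves through side $s$, and that either has entered through the opposite side or makes five turns. If $s$ is the lower side, take the passage of $\gamma'$ that ends at its first lower leaf. Otherwise take the passage of $\gamma$ that ends at its first upper leaf.

The exit parameter $b$ of $\delta$ is finite. Indeed, the boundary leaves on side $s$ are linearly ordered, compatibly with $\theta$. If $b=+\infty$, the exit leaf and all its translates lie ahead of every leaf of $\tilde\cU$. Then so does every boundary leaf on side $s$, and $\alpha$ could not enter there. In the same way the entry parameter of $\alpha$ is finite.

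Choose the lift of $\alpha$ that enters at a parameter in $[b-3,b-2)$. At the start $\alpha$ lies on side $s$ of $\delta$, and at the end $\delta$ lies on side $s$ of $\alpha$. So they intersect transversally. By (F2) there is an admissible path that enters and leaves $\tilde\cU$ through side $s$, at parameters more than two apart. By the same comparison of sides, it intersects its image under $\theta$ transversally. This contradicts (F3).
\end{proof}

\end{document}
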